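\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\C{{\mathbb C}}\def\F{{\mathbb F}}\def\P{{\mathbb P}}
\def\O{{\mathcal O}}\def\LL{{\mathcal L}}\def\VV{{\mathcal V}}
\def\Disc{{\rm Disc}}\def\loss{{\rm loss}}\def\ev{{\rm ev}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\title{The density of conductors of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $C(X)$ denote the number of positive integers up to $X$ that occur as the conductor of an elliptic curve over $\Q$. Such integers have long been expected to be rare. Indeed, Watkins~\cite{Wat} predicts that the number of curves of conductor at most $X$ is asymptotic to a constant times $X^{5/6}$. However, the best unconditional upper bound for that number is the bound $O(X^{1+\epsilon})$ of Duke and Kowalski~\cite{DK}, which says nothing about $C(X)$.

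In this article we show that almost no integer is a conductor:

\begin{theorem}\label{t1}
We have $\displaystyle\lim_{X\to\infty}C(X)/X=0$.
\end{theorem}

Equivalently, for $100\%$ of levels $N$, no newform of weight $2$ on $\Gamma_0(N)$ has rational Fourier coefficients.

We deduce Theorem~\ref{t1} from a bound for the number of curves. Call $N$ {\it $\eta$-balanced} if it has a divisor in the interval $[N^{1/2-\eta},N^{1/2+\eta}]$. The upper density of such integers tends to $0$ with $\eta$.

\begin{theorem}\label{t2}
For every $\eta>0$ there is a $\delta>0$ such that only $O(X^{1-\delta})$ isomorphism classes of elliptic curves over $\Q$ have a conductor that is at most $X$ and is not $\eta$-balanced.
\end{theorem}

No restriction is placed on the height, the Szpiro ratio, or the reduction types of the curves. As a by-product, we find that the condition on the conductor may often be dropped. Let $M(E)$ be the product of the primes $p\geq5$ at which $j(E)$ has a pole of even order.

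\begin{theorem}\label{t3}
For every $\eta>0$ there is a $\delta>0$ such that only $O(X^{1-\delta})$ isomorphism classes of elliptic curves $E$ over $\Q$ have conductor $N\leq X$ and $M(E)\geq N^\eta$.
\end{theorem}

We do not obtain a power saving for the curves that escape both theorems.

Fouvry, Nair, and Tenenbaum~\cite{FNT} proved the lower bound of order $X^{5/6}$ for the number of curves. Shankar, Shankar, and Wang~\cite{SSW} found asymptotics in large families with restricted $j$-invariant, including one with Szpiro ratio below $7/4$. For curves ordered by discriminant, Chan and Koymans~\cite{CK} recently treated the range $c_4\leq X^{8/3-\epsilon}$. Jeong, Oh, and Park~\cite{JOP} have deduced the whole of Watkins' prediction from Vojta's truncated height inequality, of which, as they report, a proof has been announced by OpenAI. Granting that inequality, their theorem implies ours. Our proofs make no use of it, nor of any form of the $abc$ conjecture.

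Our starting point is the classical passage from elliptic curves to Thue--Mahler equations (see, e.g.,~\cite{BGR}). A curve of conductor $N$ yields an integral binary cubic form $f$ and a primitive vector $v$ such that every prime factor of $\Disc(f)f(v)$ divides $6N$. There are $X^{1+o(1)}$ equations to consider, and each has $X^{o(1)}$ solutions. The problem is to show that most have none.

A solution $v$ approximates the roots of $f$, at all places together, with exponent $3$. We arrange the equations in short pencils, and prove that approximations of exponent greater than $2$ can occur for only a few members of a pencil. The proof uses an interpolation determinant, in the manner of Bombieri--Pila~\cite{BP} and Laurent~\cite{Lau}. Its zero estimate comes from a differential equation, as in the work of Osgood~\cite{Osg} and in the theory of $G$-functions~\cite{Bom}.

The main difficulty is that the primes at which $v$ approximates a root change from one equation to the next. Some of them can be held fixed along a pencil. The rest divide the value of a polynomial $\Delta(t)$, which cannot tell them apart, although they may occur in $f(v)$ to very different powers. We show that these ``moving'' primes still contribute a definite part of their weight, measured by a quadratic expression in their sizes. A combinatorial argument then shows that the moving primes can be chosen so that more than two thirds of the total weight survives. Only this last step uses the hypotheses of Theorems~\ref{t2} and~\ref{t3}.

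The counting theorem for pencils (Theorem~\ref{pencil}) is proved in Section~2. In Section~3 we construct the pencils by the geometry of numbers and deduce Theorems~\ref{t1}--\ref{t3}.

\section{On Thue--Mahler equations in a pencil of binary cubic forms}

Throughout, $X$ is large. We use freely that an integer of size $X^{O(1)}$ has $o(\log X)$ prime factors, and that only $X^{o(1)}$ integers of size $X^{O(1)}$ are composed of these primes.

Let $f$ be an integral binary cubic form with discriminant $D\neq0$ and Hessian $H_f$. Let $v\in\Z^2$ be primitive with $f(v)\neq0$. The four points of $\P^1$ given by $v$ and the roots of $f$ have $j$-invariant
\[j(f,v)=256\,H_f(v)^3/(Df(v)^2).\]
We may write $f=c\,x_1x_2x_3$, where the $x_a$ are complex linear forms with $x_1+x_2+x_3=0$ and $|\det(x_1,x_2)|=1$, and where $|c|=|D|^{1/4}$. We call $x_1,x_2$ {\it normal coordinates} for $f$, and set
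\[\|v\|=\max_a|x_a(v)|,\qquad \Lambda=\log(|D|^{1/4}\|v\|^3),\qquad \lambda_\infty=\Lambda-\log|f(v)|.\]
For a prime $p$, let $e_p={\rm ord}_pf(v)$ if $v$ is a simple root of $f$ modulo $p$, and let $e_p=0$ otherwise. The {\it weight} of $p$ is $\lambda_p=e_p\log p$. Then $\lambda_\infty\geq0$ and
\begin{equation}\label{basic}
\|v\|\leq e^{\Lambda/3},\qquad \min_a|x_a(v)|\leq2e^{-\lambda_\infty}\|v\|,\qquad \lambda_\infty+\sum_p\lambda_p\leq\Lambda.
\end{equation}

Fix $0<\kappa<1$ and put $T=X^\kappa$. A {\it pencil} consists of the following data, in which the coefficients of $f$ and $g$ and the numbers $n_0$ and $Y$ are at most $X^2$ in absolute value:
\begin{itemize}
\item[(a)] integral binary cubic forms $f_t=f+tg$, such that $D=\Disc(f)\neq0$ and the coefficients of $g$ in normal coordinates for $f$ have size at most $|D|^{1/4}T^{-2}$ (we allow $g=0$);
\item[(b)] a separable polynomial $\Delta\in\Z[t]$ of degree between $1$ and $4$, and a number $Y\geq T$ such that $|\Delta(t)|\leq Y$ for all complex $|t|\leq2T$;
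\item[(c)] for each root $\tau$ of $\Delta$, a simple root $\theta_\tau\in\P^1(\Q(\tau))$ of $f_\tau$, chosen compatibly with Galois conjugation;
\item[(d)] a positive integer $n_0$.
\end{itemize}
A {\it solution} is a pair $(t,v)$, with $t\in[0,T]$ an integer and $v\in\Z^2$ primitive, such that $\Delta(t)f_t(v)\neq0$, every prime factor of $f_t(v)$ divides $n_0\Delta(t)$, and the number $\Lambda$ attached to $(f_t,v)$ satisfies
\begin{equation}\label{range}
\tfrac1{20}\log X\leq\Lambda\leq X^2.
\end{equation}

Given a solution $(t_0,v)$, we call a prime $p$ with $e_p>0$ {\it fixed} if $p\mid n_0$ and the form $f_t$, viewed over $\F_p[t]$, has a factor linear in the two variables that vanishes at $(t_0,v)$. We call it {\it moving} if $p\nmid n_0$ and $\Delta$ has a root $\tau\in\Z_p$ with $\tau\equiv t_0$ and $\theta_\tau\equiv v$ modulo $p$. The {\it value} of the solution is
\begin{equation}\label{value}
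V=\lambda_\infty+\sum_{p\ \rm fixed}\lambda_p+\frac1{\log Y}\sum_{p,q\ \rm moving}\min(e_p,e_q)\log p\log q,
\end{equation}
where the last sum is over ordered pairs and includes $p=q$.

Finally, a {\it special section} is a pair $v(t)$ of coprime polynomials in $\C[t]$ such that $f_t(v(t))$ vanishes only at roots of $\Delta$ and $j(f_t,v(t))$ is nonconstant. A solution $(t_0,v_0)$ is {\it special} if $v_0$ is proportional to $v(t_0)$ for such a section.

Our goal in this section is the following theorem.

\begin{theorem}\label{pencil}
There is a $\delta_0>0$, depending only on $\kappa$, with the following property. In any pencil, the nonspecial solutions with $V\geq(\frac23+\kappa)\Lambda$ give only $O_\kappa(TX^{-\delta_0})$ distinct values of $j(f_t,v)$.
\end{theorem}

In Subsection~2.1 we sort the solutions into classes. In Subsections~2.2 and~2.3 we prepare the rows and columns of a determinant, which is shown to vanish in Subsection~2.4. The theorem is deduced in Subsection~2.5, and Subsection~2.6 shows that special solutions can be avoided.

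We choose an integer $k$ large in terms of $\kappa$, then $A$ large in terms of $k$, and take $X$ large in terms of $A$. In Subsections 2.1--2.4, implied constants are absolute unless they carry a subscript. A subscript $k$ also allows dependence on $\kappa$.

\subsection{Sorting the solutions}

Evertse~\cite{Ev} proved that $x+y=1$ has at most $3\cdot7^{n+2|S|}$ solutions in $S$-units of a number field of degree $n$. Applying this to the cross-ratio of $v$ and the roots of $f$, we obtain:

\begin{lemma}\label{evertse}
Given the splitting field of $f$ and a positive integer $m\leq X^{O(1)}$, there are only $X^{o(1)}$ possible values of $j(f,v)$ whose denominator is composed of primes dividing $m$.
\end{lemma}

We may thus assume that our solutions have distinct values of $j$ and distinct values of $t$.

Let $\omega-1$ be the number of primes dividing $n_0$. We sort the solutions according to:
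\begin{itemize}
\item[(i)] the size of $\Lambda$, up to a factor $1+1/k$;
\item[(ii)] the set of fixed primes, the corresponding linear factors, and the complex root of $f_t$ that $v$ approximates in (\ref{basic}); also, for each fixed $p$, a standard basis vector $u_p$ not proportional to $v$ modulo $p$;
\item[(iii)] the numbers $\lambda_\infty$ and $\lambda_p$ for $p$ fixed, each to within $\Lambda/(k\omega)$.
\end{itemize}
By (\ref{range}), this gives $O_k(1)^\omega\log X=X^{o(1)}$ classes. Fix one. From now on $\Lambda$ denotes its largest value in the class, while $\lambda_\infty$ and the $e_p,\lambda_p$ for fixed $p$ denote their smallest values. Put
\[\Lambda_0=\lambda_\infty+\sum_{p\ \rm fixed}\lambda_p,\qquad U=\Lambda/\log X\geq\tfrac1{20}.\]

\begin{lemma}\label{profile}
After dividing the class into $O_k(1)$ parts, we may assume that there are integers $0\leq a_1,\ldots,a_k\ll_kU$ such that, with $\nu=\sum_bb\,a_b$, every solution satisfies
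\[\frac k2\Lambda_0+\sum_{p\ \rm moving}\sum_{b=1}^k\min(e_p,a_b)\log p-\frac\nu k\log Y\;\geq\;\frac k2\Bigl(\frac23+\kappa\Bigr)\Lambda-O(\Lambda).\]
\end{lemma}

\begin{proof}
For an integer $y\geq1$, let $\sigma(y)\log Y$ be the sum of $\log p$ over the moving primes with $e_p\geq y$. These primes divide $\Delta(t)$, so $\sigma(y)\leq1$. Also $\log Y\sum_y\sigma(y)\leq\Lambda$, and the last term of (\ref{value}) equals $\log Y\sum_y\sigma(y)^2$.

Let $a_b$ be the number of $y$ with $\sigma(y)\geq b/k$, so that $a_b\leq kU/\kappa$. The second and third terms on the left then add up to
\[\log Y\sum_y\sum_b\max\bigl(\sigma(y)-b/k,\,0\bigr)\;\geq\;\log Y\sum_y\bigl(\tfrac k2\sigma(y)^2-\tfrac12\sigma(y)\bigr).\]
This gives the inequality. Rounding each $a_b$ down to a multiple of $\lceil U/k\rceil$ changes the left side by $O(\Lambda)$ and leaves $O_k(1)$ possibilities.
\end{proof}

We now set
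\[d=\lceil AU\rceil,\qquad s=\lceil U\rceil,\qquad L=\lfloor X^{1/A}\rfloor.\]
For fixed $p$ put $c_p=\lceil e_p/(U\sqrt A)\rceil$, and let $Q$ be the product of the $p^{c_p}$ with $c_p\geq2$. By (\ref{basic}) we have $Q\leq X^{2/\sqrt A}$, so $Q,L\leq T^{1/4}$. The class is covered by $O(T/L)$ progressions $\{t_0+Qt:0\leq t\leq L\}$, each beginning at a solution. It suffices to show that each contains at most $L^{1/2}X^{o(1)}$ solutions, for then we may take $\delta_0=1/(3A)$.

Fix such a progression and use its parameter $t$ as the parameter of the pencil. Denote its solutions by $(t_i,v_i)$, where $0\leq t_i\leq L$. The new polynomial $\Delta$ has Mahler measure at most $Y$.

\subsection{Continuing a solution along the pencil}

The map $\gamma\mapsto f\circ\gamma$ from $2\times2$ matrices to binary cubic forms has Jacobian $\pm3\,\Disc(f)$ at the identity. Hence there is a unique matrix $\gamma_i(t)$ of power series in $t-t_i$ with $\gamma_i(t_i)=1$ and $f_t\circ\gamma_i(t)=f_{t_i}$. Put $v_i(t)=\gamma_i(t)v_i$. Then $f_t(v_i(t))$ and $j(f_t,v_i(t))$ are constant.

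We substitute
\[t=t_i+E_iz,\qquad E_i=\bigl(3\,\Disc(f_{t_i})\Delta(t_i)\bigr)^2\leq X^{O(1)}.\]
By Hensel's lemma, the entries of $v_i(t)$ lie in $\Z[[z]]$. By (a), the matrix $\gamma_i(t)$ is also analytic on $|t-t_i|\leq1$, and is close to the identity there in normal coordinates.

\begin{lemma}\label{approx}
For each fixed prime $p$, and for $p=\infty$, there is a polynomial vector $w_p(t)$ of degree at most $d/k^2$, independent of $i$, with the following properties.
\begin{itemize}
\item[{\rm(i)}] For $p$ finite, $w_p\in\Z_p[t]^2$, the series $\det(w_p,u_p)$ is a unit in $\Z_p[[z]]$, and $\det(w_p,v_i(t))\in p^{e_p}\Z_p[[z]]$.
\item[{\rm(ii)}] There is a constant vector $u_\infty$ with $\det(w_\infty,u_\infty)=1$. On $|t-t_i|\leq1$ both vectors are bounded in normal coordinates, and $\det(w_\infty,v_i(t))\ll e^{\Lambda/3-\lambda_\infty}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $c_p=1$, let $w_0(t)$ be a lift, of degree at most $1$, of the zero of the chosen linear factor. If $c_p\geq2$, let $w_0$ be the corresponding $p$-adic root of $f_0$. In both cases $f_t(w_0)\equiv0\pmod{p^{c_p}}$. Write
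\[f_t(w_0+yu_p)=b_0+b_1y+b_2y^2+b_3y^3,\]
where the $b_a\in\Z_p[t]$ have degree at most $4$. Each $b_1(t_i)$ is a unit. With $y=b_1\zeta$ and $x=b_0/b_1^2$, this expression vanishes when $x+\zeta+b_2\zeta^2+b_1b_3\zeta^3=0$. The solution $\zeta$ is a power series in $x$ whose $n$th coefficient is a polynomial in $\Z_p[t]$ of degree $O(n)$.

Truncate this series after the term $n=\lceil e_p/c_p\rceil\ll U\sqrt A$, and put $w_p=b_1^{2n}(w_0+yu_p)$. This is a polynomial vector of degree $O(n)$ with $f_t(w_p)\equiv0\pmod{p^{e_p}}$. Now $w_p$ and $v_i(t)$ are roots of $f_t$ over the local ring $\Z_p[[z]]/p^{e_p}$, and they reduce to the same simple root. Hence they are proportional, proving (i).

By (a), the chosen complex root of $f_t$ has the form $w_0+y(t)u_\infty$, with $y$ analytic and bounded on $|t|\leq T$. The $n$th Taylor polynomial of $y$ has error $O(T^{-n/2})$ on $|t|\leq L+1$. Taking $n=\lceil2U/\kappa\rceil$ and using (\ref{basic}), we obtain (ii).
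\end{proof}

\subsection{A lattice of auxiliary polynomials}

Consider polynomials $F(t,x)$ of degree less than $d$ in $t$ that are homogeneous of degree $k$ in the vector $x$. Give this space the Hermitian norm for which the monomials in $t$ and the normal coordinates are orthonormal. The integral polynomials then form a lattice of covolume $1$.

For $0\leq b\leq k$ let $n_b=a_{b+1}+\cdots+a_k$, so that $\sum n_b=\nu$. For each root $\tau$ of $\Delta$, let $y$ be a local equation of the curve $f_t(x)=0$ at $(\tau,\theta_\tau)$. Then $t-\tau$ and $y$ are local coordinates there. Let $\VV$ be the lattice of integral $F$ that lie, for every $\tau$, in the ideal generated by the elements $(t-\tau)^{n_b}y^b$. This ideal does not depend on the choice of $y$, and membership in it amounts to $\nu$ linear conditions.

\begin{lemma}\label{covol}
The lattice $\VV$ has rank $n\geq kd$, and
\[\frac1n\log{\rm covol}(\VV)\leq\frac\nu k\log Y+O(\Lambda).\]
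\end{lemma}

\begin{proof}
We have $\nu\ll_kU$, and so $n\geq(k+1)d-4\nu\geq kd$. The covolume of $\VV$ equals that of its annihilator in the dual lattice, which has rank at most $4\nu$. Returning to the standard coordinates changes the latter covolume by a factor $X^{O_k(\nu)}$. It then becomes the height of the space spanned by the linear conditions. This is at most the product of their absolute heights~\cite[\S2.8]{BG}.

The root of $f_t$ through $\theta_\tau$ is a power series in $t-\tau$. As in the proof of Lemma~\ref{approx}, its first $\nu$ coefficients are integral polynomials, of degree $O(\nu)$ and length $e^{O(\nu)}$, in boundedly many algebraic numbers of height $X^{O(1)}$. The Taylor coefficients at $\tau$ of the powers of $t$ are the numbers $\binom ia\tau^{i-a}$ with $i<d$. So each condition at $\tau$ has logarithmic height at most $d\,h(\tau)+O_k(\nu\log X+d)$.

Since $\sum_\tau h(\tau)\leq\log Y$, we find
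\[\frac1n\log{\rm covol}(\VV)\leq\frac\nu k\log Y+O_k\Bigl(\frac{\nu^2\log X}d+\nu\Bigr).\]
The error is $O_k(\Lambda/A+\Lambda/\log X)$, which is $O(\Lambda)$.
\end{proof}

\subsection{The determinant}

For $F\in\VV$, let $\ev(F)$ be the list of the coefficients of $1,z,\ldots,z^{s-1}$ in all the series $F(t,v_i(t))$. These coefficients are integers.

\begin{proposition}\label{kernel}
There is a nonzero $F\in\VV$ with $\ev(F)=0$.
\end{proposition}

\begin{proof}
Otherwise the matrix of $\ev$, on a basis of $\VV$, has a nonzero $n\times n$ minor $\Omega$. We estimate $\Omega$ at each place.

Let $p$ be a fixed prime, and write $w,u$ for $w_p,u_p$. From the identity $\det(w,u)x=\det(x,u)w+\det(w,x)u$ we get
\begin{equation}\label{expand}
\det(w,u)^kF(t,x)=\sum_{b=0}^kR_b(t)\det(w,x)^b\det(x,u)^{k-b}.
\end{equation}
Here $R_b\in\Z_p[t]$ depends linearly on $F$ and has at most $d_1=\lfloor(1+1/k)d\rfloor$ coefficients. By Lemma~\ref{approx}, the matrix of $\ev$ therefore has the form $\sum_bp^{be_p}M_b$, with each $M_b$ integral of rank at most $d_1$. Expand $\Omega$ by multilinearity in its columns. A nonzero term takes at most $d_1$ columns from each $M_b$, so the sum of the indices $b$ that it uses is at least
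\[\sum_{l=0}^{n-1}\lfloor l/d_1\rfloor\geq n(k/2-2).\]
Hence ${\rm ord}_p\Omega\geq n(k/2-2)e_p$.

Next let $p$ be a moving prime of the $i$th solution, with root $\tau\in\Z_p$. Choose a primitive root $w\in\Z_p[[t-\tau]]^2$ of $f_t$ through $\theta_\tau$, and a vector $u$ completing it to a basis. By the definition of $\VV$,
\[F(t,w+yu)\in\sum_b(t-\tau)^{n_b}y^b\,\Z_p[[t-\tau]].\]
Along $v_i(t)$ we have $t-\tau\in p\Z_p[[z]]$ and $y\in p^{e_p}\Z_p[[z]]$. Also $n_b+be_p\geq\sum_c\min(e_p,a_c)$ for every $b$. So each row belonging to this solution is divisible by $p$ to the power $\sum_c\min(e_p,a_c)$.

At the infinite place, $|\Omega|$ is ${\rm covol}(\VV)$ times the absolute value of the same minor on an orthonormal basis of $\VV\otimes\C$. By (\ref{expand}), the matrix on that basis is $\sum_be^{-b\lambda_\infty}M_b$, with each $M_b$ of rank at most $d_1$. Cauchy's inequality on $|t-t_i|\leq1$ bounds the entries of $M_b$ by
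\[O_k\bigl(d(L+1)^dE_i^s\,e^{k\Lambda/3}\bigr)\leq e^{k\Lambda/3+O(\Lambda)}.\]
The same expansion as before, with $\log n=O(\Lambda)$ and Lemma~\ref{covol}, gives
\[\frac1n\log|\Omega|\leq\frac k3\Lambda-\frac k2\lambda_\infty+\frac\nu k\log Y+O(\Lambda).\]

No prime is both fixed and moving. Comparing the last bound with the divisibility of $\Omega$, and applying Lemma~\ref{profile} to each row, we obtain
\[\frac k2\Bigl(\frac23+\kappa\Bigr)\Lambda\leq\frac k3\Lambda+O(\Lambda).\]
This is false when $k$ is large in terms of $\kappa$.
\end{proof}

\subsection{Zeroes of the auxiliary polynomial}

We now finish the proof of Theorem~\ref{pencil}. Implied constants may depend on $k$ and $A$. Factor the polynomial of Proposition~\ref{kernel} over $\Q$ as $c(t)\Phi_1\cdots\Phi_r$, where $r\leq k$ and each $\Phi_a$ is irreducible of positive degree in $x$.

{\it Suppose first that $s\geq2(k+1)$.} Along each $v_i(t)$, one of the factors vanishes to order at least $s/(k+1)\geq2$. For the factor $c(t)$ this happens $O(d/s)=O(1)$ times. Let $\Phi$ be one of the other factors.

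Differentiating $f_t\circ\gamma_i=f_{t_i}$ shows that $v_i'(t)=\Gamma(t)v_i(t)$. Here the matrix $\Gamma$ is determined by $\partial_tf_t+\nabla f_t\cdot\Gamma x=0$, and so is independent of $i$. By Cramer's rule, $\Disc(f_t)\Gamma$ is polynomial of degree at most $3$. Put
\[\Phi^*=\Disc(f_t)\,(\partial_t\Phi+\nabla\Phi\cdot\Gamma x).\]
If $\Phi\nmid\Phi^*$, their resultant with respect to $x$ is a nonzero polynomial in $t$ of degree $O(d)$. It vanishes to order at least $s/(k+1)-1$ at each $t_i$ in question, so there are $O(1)$ of them.

If $\Phi\mid\Phi^*$ and $\Phi(t_i,v_i)=0$, then $\Phi(t,v_i(t))$ vanishes identically. Hence $\Phi$ divides $256H_{f_t}^3-j_i\Disc(f_t)f_t^2$, where $j_i=j(f_{t_i},v_i)$. As the $j_i$ are distinct and $\Phi\nmid f_t$, this happens for at most one $i$. Thus the progression contains $O(1)$ solutions.

{\it Suppose next that $s<2(k+1)$.} Then $d=O(1)$ and the $v_i$ have size $X^{O(1)}$. We retain only the fact that some nonzero $F$ of bounded degree vanishes at all the $(t_i,v_i)$. By Cramer's rule we may take its coefficients, and hence those of its factors, to be integers of size $X^{O(1)}$.

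The factor $c(t)$ accounts for $O(1)$ solutions. For factors of degree at least $2$ in $x$ we use Walkowiak's theorem~\cite{Wal}: an irreducible polynomial in $\Z[t,y]$ of bounded degree and height at most $H\geq3$, having degree at least $2$ in $y$, becomes reducible for only $L^{1/2}(\log HL)^{O(1)}$ integers $t\in[0,L]$. Such a factor therefore accounts for $L^{1/2}X^{o(1)}$ solutions.

A factor of degree $1$ defines a pair $v(t)$ of coprime integral polynomials. Suppose that $v(t_i)$ is a multiple of $v_i$ for at least two $i$. Since the $j_i$ are distinct and the solutions are not special, $f_t(v(t))$ has an irreducible nonconstant factor $R\in\Z[t]$ that is coprime to $\Delta$. The greatest common divisor of the entries of $v(t_i)$ divides a fixed nonzero integer $m\leq X^{O(1)}$. By the definition of a solution, every prime factor of $R(t_i)$ then divides $m\,n_0\,{\rm Res}(R,\Delta)$. This leaves $X^{o(1)}$ values of $R(t_i)$, and so of $t_i$. Theorem~\ref{pencil} follows.

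\subsection{Avoiding special sections}

Up to the action of ${\rm GL}_2(\C)$ and a scaling of $\Delta$, every pencil that we use belongs to one of the following families, each with a parameter $\xi\in\C^r$:
\begin{itemize}
\item[(i)] $f_t=xy(x+y)+t\xi$ with $\xi$ a cubic form, and $\Delta=\Disc(f_t)$;
\item[(ii)] $f_t=y(x^2-(1+t\xi)y^2)$ and $\Delta=1+t\xi$;
\item[(iii)] $f_t=xy(x+y)$ and $\Delta=(1+t\xi_1)\cdots(1+t\xi_r)$, where $r\leq3$.
\end{itemize}

\begin{lemma}\label{generic}
There are a finite set $J_0\subset\C$ and a constant $C_0$ with the following property. For each of these families and each $j\notin J_0$, there is a hypersurface in $\C^r$ of degree at most $C_0$ outside which $\Delta$ is separable of degree $r$ and no special section has $j(f_0,v(0))=j$.
\end{lemma}

\begin{proof}
Given a special section, the cross-ratio of $v(t)$ and the roots of $f_t$ gives a nonconstant solution of $x+y=1$ in $S$-units of the splitting field of $f_t$ over $\C(t)$. Here $S$ consists of the places above $\infty$ and above the roots of $\Delta(t)\Disc(f_t)$. By Mason~\cite[Ch.~I]{Mas}, there are finitely many such solutions, and their degrees are bounded in terms of $|S|$ and the genus. Thus each $\xi$ has finitely many special sections up to scaling, and they have bounded degree.

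The pairs $(\xi,j(f_0,v(0)))$ consequently form a constructible subset of $\C^{r+1}$ of dimension at most $r$. Let $P(\xi,j)$ be a nonzero polynomial vanishing on it, and let $J_0$ be the set of $j$ for which $P(\,\cdot\,,j)$ is identically zero. Finally, $\Delta$ is separable of degree $r$ outside a further fixed hypersurface.
\end{proof}

\section{Pencils of Thue--Mahler equations and Theorems 1--3}

We prove Theorems~\ref{t2} and~\ref{t3} together, and may assume $\eta<1/10$. Let $\eps$ be a sufficiently small absolute multiple of $\eta^2$. Put $\kappa=\eps/100$ and $T=X^\kappa$, and let $\delta_0$ be given by Theorem~\ref{pencil}. Put $\alpha=\min(\delta_0,\kappa)/10$. One more constant $0<\beta\leq\eps/1000$ will be chosen at the very end.

\subsection{From curves to forms}

Let $E$ have conductor $N\leq X$, and take a model $y^2=P(x)$ with $P\in\Z[x]$ monic that is minimal at all $p\geq5$. Let $K=\Q[x]/(P)$, and let $f$ be the index form on $\O_K/\Z\cong\Z^2$. Its discriminant $D$ is that of the \'etale algebra $K$. Write the image of $x$ in $\O_K/\Z$ as $nv$ with $v$ primitive. Then
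\[\Disc(P)=n^6Df(v)^2,\qquad c_4=16n^2H_f(v),\qquad j(E)=j(f,v).\]

Thus every prime $p\geq5$ dividing $Df(v)$ divides $N$. If $p^2\mid D$, or if $v$ is a multiple root of $f$ modulo $p$, then the reduction at such a prime is additive. Since $\O_K$ is maximal, $v$ is a simple root modulo any prime $p$ with $p^2\mid f(v)$; see~\cite{DH}. The number $M=M(E)$ is the product of the primes $p\geq5$ that divide $f(v)$ but not $D$. Let $D_1$ be the product of the primes $p\geq5$ that divide $D$ exactly once.

\begin{lemma}\label{reduce}
After discarding $O(X^{1-\beta/2})$ curves, we may assume that $j(E)\notin J_0\cup\{0,1728\}$, that $(\ref{range})$ holds, and that
\[N\geq X^{1-\beta},\quad X^{1-3\beta}\ll|D|M\ll X,\quad D_1\gg|D|X^{-2\beta},\quad \lambda_\infty+\sum_p\lambda_p\geq(1-\eps)\Lambda.\]
Moreover, at most $X^{\beta+o(1)}$ of the remaining curves share a $j$-invariant.
\end{lemma}

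\begin{proof}
By Lemma~\ref{evertse}, the algebra $K$ and the set of bad primes leave $X^{o(1)}$ possibilities for $E$. Let $c=c_0c_1c_2$ be the product of the additive primes $p\geq5$, where $c_a$ collects those with ${\rm ord}_pD=a$. Let $m$ be the product of the multiplicative primes not dividing $6D$. Then $|D|\ll N/(c_0^2c_1m)$.

The number of \'etale cubic algebras with $|D|\leq Z$ and $c_2^2\mid D$ is $O(c_2^{-2+o(1)}Z)$ by~\cite[Lemma~3.3]{BBP}. Sum this over $c_0$, $c_2$, and $m$, choosing $c_1$ among the divisors of $D$ in a dyadic range. We find that at most $X^{1-\beta+o(1)}$ curves have $c>X^\beta$ or $N<X^{1-\beta}$. The displayed inequalities and the last assertion hold for the other curves. Any single value of $j$ accounts for at most $X^{1/2+o(1)}$ curves.

Lift $v$ to $\O_K$, and let $\rho$ be the largest distance between its conjugates. Then $\rho^6=|D|e^{2\Lambda}$. The lift of $3v$ with trace zero has characteristic polynomial $x^3+ax+b$ with $a\ll\rho^2$ and $b\ll\rho^3$, and this determines $j$. So only $O(X^{11/12})$ values of $j$ have $\Lambda\leq\frac1{20}\log X$. Finally, Murty and Pasten~\cite{MP} proved that the Faltings height of $E$ is $O(N\log N)$. Hence $\Lambda\ll N\log N$.
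\end{proof}

\subsection{Choosing the primes that move}

For a squarefree integer $W>1$, define
\[\loss(W)=\sum_{p\mid W}\lambda_p-\frac1{\log W}\sum_{p,q\mid W}\min(e_p,e_q)\log p\log q.\]
For a prime $q$, put $x_q=\min\bigl(1,\log q/\log(|D|^{1/2}X^\eps)\bigr)$.

\begin{lemma}\label{types}
Every remaining curve counted in Theorem~$\ref{t2}$ or~$\ref{t3}$ is of one of the following types.
\begin{itemize}
\item[{\rm(A)}] Some divisor $m\geq X^{2\eps}$ of $M$ has $\sum_{p\mid m}\lambda_p\leq\Lambda/4$.
\item[{\rm(B)}] Some prime factor $q>X^{2\eps}$ of $M$ has $(1-x_q)\lambda_q\leq(\frac13-3\eps)\Lambda$.
\item[{\rm(C)}] We have $|D|\geq X^{2/3}$ and $M\leq|D|^{3/8}$, and there is a factorization $D_1=GW$ with $G^2M\leq|D|X^{-\eps}$ and $\loss(W)\leq(\frac13-10\eps)\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
List the primes of $D_1$ in decreasing order of $e_p$. Given one of them, $p_*$, write $D_1=G_+p_*G_-$, where $G_+$ is the product of the earlier primes. Let $S(y)$ be the sum of $\log p$ over $p\mid D_1$ with $e_p\geq y$, and put
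\[w_1=\sum_{1\leq y\leq e_{p_*}}S(y),\qquad w_2=\sum_{y>e_{p_*}}S(y).\]
Then $w_1+w_2=\sum_{p\mid D_1}\lambda_p$. We claim that
\begin{equation}\label{losses}
\loss(p_*G_-)\leq\Bigl(1-\frac{\log G_+p_*}{\log D_1}\Bigr)w_1,\qquad \loss(G_+p_*)\leq w_2.
\end{equation}
Indeed, $\loss(W)=\sum_yS_W(y)(1-S_W(y)/\log W)$, where $S_W$ is the analogue of $S$ for $W$. For $W=G_+p_*$ only the terms $y>e_{p_*}$ occur. For $W=p_*G_-$ only the terms $y\leq e_{p_*}$ occur. These have $S(y)\geq\log G_+p_*$ and equal
\[\frac{S(y)-\log G_+}{\log D_1-\log G_+}\,(\log D_1-S(y))\leq\frac{S(y)}{\log D_1}\,(\log D_1-S(y)).\]
This proves (\ref{losses}).

Suppose that $M\leq X^{\eta/2}$. Then the curve is not counted in Theorem~\ref{t3}, so $N$ is not $\eta$-balanced. Take the first $p_*$ with $G_+p_*>N^{1/2}$. Since $D_1\mid N$, we have $G_+p_*>N^{1/2+\eta}$ and $G_\pm<N^{1/2-\eta}$. Thus both choices $G=G_\pm$ satisfy the size conditions in (C). By (\ref{losses}), one of them has
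\[\loss(W)\leq\min\bigl((\tfrac12-\eta)w_1,\,w_2\bigr)\leq\frac{1-2\eta}{3-2\eta}\,\Lambda\leq(\tfrac13-10\eps)\Lambda.\]

Now suppose that $M>X^{\eta/2}$ and that (A) and (B) fail. The primes of $M$ up to $X^{2\eps}$ have product less than $X^{16\eps}$. Otherwise they would yield four coprime divisors of size at least $X^{2\eps}$, one of which satisfies (A). Let $r\geq1$ be the number of larger primes $q\mid M$, and let $x$ be the sum of their $x_q$. Each has $x_q<1$ and $\lambda_q>(\frac13-3\eps)\Lambda/(1-x_q)$. By (\ref{basic}) and convexity, $r\leq3$ and $r^2/(r-x)\leq3+O(\eps)$. Hence $x\leq\frac23+O(\eps)$.

Put $\mu=\log M/\log|D|$. We have $\log M=\frac x2\log|D|+O(\eps\log X)$. Therefore $|D|\geq X^{3/4-O(\eps)}$, $x=2\mu+O(\eps)$, and $\eta/3\leq\mu\leq3/8$. The primes of $M$ have total weight at least $(\frac13(1+x)-O(\eps))\Lambda$, so
\[w_1\leq\bigl(\tfrac23(1-\mu)+O(\eps)\bigr)\Lambda\]
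for any $p_*$. Take the first $p_*$ with $(G_+p_*)^2M>|D|X^{-\eps}$, and let $G=G_+$. Then (\ref{losses}) gives
\[\loss(W)\leq\Bigl(\frac{1+\mu}2\cdot\frac{2(1-\mu)}3+O(\eps)\Bigr)\Lambda=\Bigl(\frac{1-\mu^2}3+O(\eps)\Bigr)\Lambda.\]
The implied constants are absolute, so (C) holds by our choice of $\eps$.
\end{proof}

\begin{proposition}\label{count}
There is a $\delta_1>0$, independent of $\beta$, such that the remaining curves of types {\rm(A)}, {\rm(B)}, and {\rm(C)} have only $O(X^{1-\delta_1})$ distinct $j$-invariants.
\end{proposition}

Type (A) needs no pencil. There are at most $X^{1-2\eps+o(1)}$ pairs $(K,M/m)$. Fix one, together with a form $f$. Sort the vectors $v$ into $X^{o(1)}$ classes as in (i)--(iii) of Subsection~2.1, using $\infty$ and the primes of $6DM/m$, with $k$ a large constant. These places have total weight at least $(\frac34-\eps)\Lambda$. If $v$ and $v'$ lie in one class, then $\det(v,v')$ is divisible by $\prod p^{e_p}$ and is $O(e^{2\Lambda/3-\lambda_\infty})$. It therefore vanishes, and each class gives a single $j$.

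For the other two types we restrict $|D|$ to $(D_0/2,D_0]$, and similarly restrict $M$, $G$, and $q$ to dyadic ranges ending at $M_0$, $G_0$, and $q_0$. Thus $D_0M_0\ll X$. We keep one curve for each $j$. By Lemma~\ref{evertse}, each pair $(K,M)$ accounts for $X^{o(1)}$ values of $j$.

\subsection{A uniformity estimate}

Our pencils will be progressions in lattices. The following standard lemma reduces their construction to a count of dual vectors.

\begin{lemma}\label{lattice}
Let $\LL\subset\R^n$ be a lattice, let $B>0$ and $R\geq1$, and let $\phi$ be the number of nonzero vectors of length at most $R/B$ in the dual lattice. If $\phi=0$, then $\LL$ has a basis of vectors of length $O_n(B/R)$. If $\phi>0$, then $\LL$ has $O_n(\phi B^n/{\rm covol}(\LL))$ points of length at most $B$.
\end{lemma}

\begin{proof}
The first assertion is Mahler's transference theorem. For the second, apply Poisson summation to a nonnegative majorant of the ball whose Fourier transform is supported in the ball of radius $1/B$.
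\end{proof}

We call $\LL$ {\it good} if $\phi=0$, and {\it bad} otherwise. Suppose that $\LL$ is good and that $g\in\LL$ is nonzero of length $O(B/T)$. Then any set of points of $\LL$ of length at most $B$ is covered by
\begin{equation}\label{cover}
O\bigl(B^n/(T\,{\rm covol}(\LL))\bigr)
\end{equation}
progressions $\{x+tg:0\leq t\leq T\}$, each beginning at a point of the set. Indeed, we may choose these progressions greedily so that they are disjoint.

Let $G$ and $M$ be coprime squarefree integers prime to $6$, and let $r\in\P^1(\Z/GM)$. Let $\LL(G,M,r)$ be the lattice of integral binary cubic forms for which $r$ is a root modulo $M$ and a multiple root modulo $G$. Its index in $\Z^4$ is $G^2M$. The next estimate is of the same kind as those behind the level of distribution $1/2$ for cubic discriminants in Taniguchi--Thorne~\cite{TT}.

\begin{lemma}\label{uniform}
Suppose that $X^{1/6}\leq B\leq X$, $M_0\ll B^{3/2}$, and $G_0^2M_0\ll B^4X^{-\eps}$. Take $R=T^3$. Then the sum of $\phi$ over the lattices $\LL(G,M,r)$, with $G$ and $M$ in their dyadic ranges, is $O((G_0M_0)^2X^{-\eps/4})$.
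\end{lemma}

\begin{proof}
Put $\zeta=T^3/B$ and $Z=G_0M_0\zeta$. A dual vector to be counted has the form $\xi/(GM)$, where $\xi\in\Z^4$ and $0<|\xi|\leq Z$. Identify $\xi$ with the form $\sum\binom3i\xi_ix^{3-i}y^i$, and put $\ell=r_1x+r_2y$. Then $\xi$ is divisible by $\ell^2$ modulo $G$ and by $\ell^3$ modulo $M$.

Assume first that $\xi$ is nonzero modulo every prime of $GM$, so that $\xi$, $G$, and $M$ determine $r$. We ignore factors $X^{o(1)}$ and distinguish three cases.

There are $O(Z)$ forms $\xi$ with a triple root, and they contribute $ZG_0M_0$.

There are $O(Z^2)$ other forms of discriminant zero. For these $M$ divides the nonzero Hessian, so they contribute $Z^2G_0$.

If $\Disc(\xi)\neq0$, then $GM\mid\Disc(\xi)$, and it suffices to count the forms $\xi$. They satisfy $\xi_1^2\equiv\xi_0\xi_2$ and $\xi_0\xi_3\equiv\xi_1\xi_2$ modulo $M$. Those with $\xi_1^2=\xi_0\xi_2$ number $O(Z^3)$. For the others, $M$ divides the nonzero integer $\xi_1^2-\xi_0\xi_2$. The number $u=\gcd(M,\xi_0)$ divides $\xi_1$ and $\xi_2$, and $\xi_3$ is determined modulo $M/u$. These forms contribute
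\[\sum_{u\leq Z}(Z/u)^3(1+Zu/M_0)\ll Z^3+Z^4/M_0.\]

The total is thus at most
\[(G_0M_0)^2\bigl(\zeta+G_0\zeta^2+G_0M_0\zeta^3+G_0^2M_0\zeta^4\bigr)\ll(G_0M_0)^2X^{-\eps/3}.\]

In general, let $u$ be the greatest common divisor of $GM$ and the entries of $\xi$. Apply the bound just proved to $\xi/u$ and the parts of $G$ and $M$ prime to $u$. For $u$ in a dyadic range this gains a factor $u^{-2}$. There are $u^2X^{o(1)}$ choices for $u$, its division between $G$ and $M$, and $r$ modulo $u$. The lemma follows.
\end{proof}

\subsection{Curves of type (C): moving the form}

Put $B=D_0^{1/4}X^\alpha$, $C=\lceil4\max(C_0,1/\eps)\rceil$, and $n_0=C!\,GM$.

Suppose first that $K$ is a field. By reduction theory we may choose $f$ with coefficients bounded by constant multiples of $D_0^{1/4}(h^{-3},h^{-1},h,h^3)$, where $h\geq1$ is a power of $2$. The first coefficient is nonzero, so a fixed dilate of this box has $O(D_0)$ integral points. It contains the distinct forms $f(x+ny,y)$ for $0\leq n\leq h^2$. Hence each $h$ accounts for $O(D_0/h^2)$ fields. After discarding $X^{1-2\alpha/3+o(1)}$ values of $j$, we may assume that $f$ has length at most $B$.

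The forms $x_1,x_2,x_3$ then have norm $O(X^\alpha)$. Indeed, the product of the three norms is $O(X^\alpha)$, while the product of any two is at least $1$.

The form $f$ lies in $\LL=\LL(G,M,r)$, where $r$ is the double root of $f$ modulo $G$ and is $v$ modulo $M$. By Lemmas~\ref{lattice} and~\ref{uniform}, the bad lattices account for at most $B^4M_0X^{-\eps/4+o(1)}\ll X^{1-\eps/5}$ values of $j$.

In a good lattice, take a basis $g_1,\ldots,g_4$ of length $O(B/T^3)$, and consider the directions
\[g=C!\,(b_1g_1+\cdots+b_4g_4),\qquad 1\leq b_i\leq C.\]
Put $\Delta(t)=\Disc(f+tg)/G\in\Z[t]$. By Lemma~\ref{generic}(i), for all but a proportion $C_0/C$ of these directions, $\Delta$ is separable of degree $4$ and $(0,v)$ is not special. In that case each $f_\tau$ is a smooth point of the discriminant hypersurface, and so has a unique simple root $\theta_\tau$.

If $p\mid W$ and $p>C$, then $f$ is a smooth point of that hypersurface modulo $p$. Thus $p\mid\Delta'(0)$ for a proportion at most $1/C$ of the directions. By averaging, we can assign to each curve a direction as above for which the primes $p>C$ dividing both $W$ and $\Delta'(0)$ have total weight at most $\eps\Lambda$.

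For each lattice and direction, cover the forms assigned to it by progressions as in (\ref{cover}). Each progression is a pencil, with $Y$ a constant multiple of $B^4/G$; condition (a) holds since $4\alpha<\kappa$. Our curves give nonspecial solutions in these pencils.

We check their values. Every prime $p\mid n_0$ with $e_p>0$ is fixed, because modulo $p$ the form $f_t$ is constant, or has the constant root $r$, or has the constant double root $r$. Every prime $p>C$ dividing $W$ but not $\Delta'(t)$ is moving, by Hensel's lemma. Also $W\geq X^{1/3}$, so $\log W\geq(1-\eps)\log Y$. Omitting primes of total weight $w$ from the last term of (\ref{value}) lowers it by at most $2w$, and omitting the primes up to $C$ lowers it by $o(\Lambda)$. Therefore
\[V\geq\Lambda-\loss(W)-5\eps\Lambda\geq(\tfrac23+\kappa)\Lambda.\]

There are $(G_0M_0)^2X^{o(1)}$ lattices. By Theorem~\ref{pencil}, the number of values of $j$ is at most
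\[(G_0M_0)^2X^{o(1)}\cdot\frac{B^4}{TG_0^2M_0}\cdot TX^{-\delta_0}\ll X^{1-\delta_0/2}.\]

If $K$ is not a field, it is the product of $\Q$ and a quadratic field. We may take $f=y(x^2+bxy+\frac14(b-D)y^2)$ with $b\in\{0,1\}$. Use the directions $g=-cn_0y^3$ with $1\leq c\leq C$. Then $\Delta(t)=(D+4cn_0t)/G$, and $\theta_\tau$ is the root $y=0$. Take $Y=2D_0/G$. Conditions (a) and (b) hold because $GM\leq|D|X^{-\eps}$. By Lemma~\ref{generic}(ii), each curve is nonspecial for some $c$, and its value is bounded as before. For given $G$ and $M$, the multiples $D$ of $G$ are covered by $O(D_0/(GT))$ progressions. This gives $O(X^{1-\delta_0})$ values of $j$, and completes the proof for type (C).

\subsection{Curves of type (B): moving a prime ideal}

Here we keep $f$ constant. The root $v$ of $f$ modulo $q$ lifts to $\Q_q$. It thus determines a field factor $K'$ of $K$, a root $\theta\in\P^1(K')$ of $f$, and a prime $\mathfrak q$ of $K'$ of norm $q$. Let $n\leq3$ be the degree of $K'$ and $D'\leq D_0$ its absolute discriminant. There are at most $X^{1+o(1)}/q_0$ triples $(K,K',M/q)$. Fix one, and let $\mathcal N$ be the number of values of $j$ belonging to it. We must show that $\mathcal N$ is smaller than $q_0$ by a power of $X$.

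Put $Y_0=\max(q_0,D_0^{1/2}X^\eps)$. We may assume that $K'$ has at least $(Y_0/q_0)X^{-2\alpha}$ ideals $\mathfrak b$ of norm at most $Y_0/q_0$. This is clear if $K'=\Q$ or $Y_0=q_0$. Otherwise $D_0\geq X^{2\eps}$, and we use a result of Ellenberg, Pierce, and Wood~\cite{EPW}: for small fixed $\alpha>0$, all but $O(D_0^{1-\alpha/2})$ quadratic and cubic fields of absolute discriminant at most $D_0$ have at least $P/\log^2P$ completely split primes up to $P=D_0^\alpha$. Products of $\lfloor\log(Y_0/q_0)/\log P\rfloor$ distinct primes above these supply the ideals. The exceptional fields account for at most $X^{1-\alpha\eps+o(1)}$ values of $j$ in all.

Consider the lattices $\LL=yI\subset K'\otimes\R$, where $I$ is a fractional ideal, $y$ is totally positive, and ${\rm N}(y){\rm N}(I)=1$. They have covolume $\asymp D'^{1/2}$. Their classes form the Arakelov class group (see~\cite{Sch}), whose volume is at most $D'^{1/2}X^{o(1)}$ by the class number formula. A nonzero $\mu\in\LL$ represents the integral ideal $\mu\LL^{-1}$, of norm $|{\rm N}(\mu)|$.

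We use the maximum norm on $K'\otimes\R$ and integrate over the class of $\LL$. For a given ideal of norm $m$, the integral of the number of its representatives of length at most $B$ is proportional to the volume of
\[\{y>0:\ {\rm N}(y)=m,\ |y|\leq B\}\]
in logarithmic coordinates. For $B\leq X^{O(1)}$ this volume is at most $X^{o(1)}$. It vanishes if $m>B^n$, and is $\gg1$ if $m\leq B^n/2$.

Take $B=(2Y_0)^{1/n}$. Let $\psi(\LL)$ be the number of pairs $(j,\mu)$ with $0\neq\mu\in\mathfrak q\LL$ and $|\mu|\leq B$, where $\mathfrak q$ is the prime attached to $j$. The ideals $\mathfrak q\mathfrak b$ show that
\begin{equation}\label{lower}
\int\psi(\LL)\,d\LL\gg\mathcal N\,(Y_0/q_0)X^{-2\alpha}.
\end{equation}

We bound the integral using Lemma~\ref{lattice} with $R=T$. The trace dual of $\LL$ is $D'^{-1/n}\LL'$, where $\LL\mapsto\LL'$ is a measure-preserving map of the Arakelov class group. Hence $\int\phi\,d\LL\leq D'T^nY_0^{-1}X^{o(1)}$. Each $\mu$ belongs to $X^{o(1)}$ pairs. So the bad lattices contribute at most $D'^{1/2}T^nX^{o(1)}\ll Y_0X^{-\eps/2}$.

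In a good lattice take a basis $g_i$ of length $O(B/T)$, and consider the directions $g=\sum b_ig_i$ with $1\leq b_i\leq C$. Put
\[f_t=f,\qquad \Delta(t)={\rm N}(\mu+tg)\in\Z[t],\qquad n_0=6|D|M/q.\]
By Lemma~\ref{generic}(iii), we can assign to each pair $(j,\mu)$ a direction $g\notin\mathfrak q\LL$ for which $\Delta$ is separable of degree $n$ and $(0,v)$ is not special. The roots of $\Delta$ are the conjugates of $\tau=-\mu/g\in K'$, and we put $\theta_\tau=\theta$.

Cover the points assigned to each direction by progressions as in (\ref{cover}). Each is a pencil, with $Y$ a constant multiple of $Y_0$. The primes $p\mid n_0$ with $e_p>0$ are fixed. The prime $q$ is moving, through the embedding $K'\to\Q_q$ given by $\mathfrak q$. Thus
\[V\geq(1-\eps)\Lambda-\Bigl(1-\frac{\log q}{\log Y}\Bigr)\lambda_q\geq(\tfrac23+\kappa)\Lambda.\]
Since $g\notin\mathfrak q\LL$ and $T<q$, a value of $j$ occurs at most once in a progression. Theorem~\ref{pencil} now gives $\psi(\LL)\ll Y_0D'^{-1/2}X^{-\delta_0}$. Comparing with (\ref{lower}), we obtain
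\[\mathcal N\ll q_0X^{2\alpha}\bigl(X^{-\eps/2}+X^{-\delta_0+o(1)}\bigr).\]
This completes the proof of Proposition~\ref{count}.

\subsection{Proofs of Theorems 1--3}

\noindent{\bf Proof of Theorems~\ref{t2} and~\ref{t3}:} Choose $\beta=\min(\delta_1/2,\eps/1000)$. By Lemmas~\ref{reduce} and~\ref{types} and Proposition~\ref{count}, the number of curves in question is
\[O\bigl(X^{1-\beta/2}+X^{1-\delta_1+\beta+o(1)}\bigr)=O(X^{1-\beta/2}).\qquad\Box\]

\noindent{\bf Proof of Theorem~\ref{t1}:} Fix a small $\eta>0$. By Theorem~\ref{t2}, only $o(X)$ conductors up to $X$ fail to be $\eta$-balanced. An $\eta$-balanced integer in $[X^{1-\eta},X]$ has a divisor between $X^{1/2-2\eta}$ and $X^{1/2+\eta}$. By Ford~\cite[Theorem~1]{Ford}, for large $X$ the number of integers up to $X$ with such a divisor is $O(\eta^cX)$, where $c=1-(1+\log\log2)/\log2>0$ and the implied constant is absolute. Hence $\limsup C(X)/X\ll\eta^c$. Since $\eta$ was arbitrary, the theorem follows. $\Box$

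\end{document}
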